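\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[leqno]{amsmath}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\FV}{\operatorname{FV}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\step}[2]{\vspace{1ex}{\sc STEP #1 (#2)}:\ }

\begin{document}

\title{\bf Higher-dimensional Dehn functions\\ of non-uniform lattices above the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be an irreducible non-uniform lattice acting on a symmetric space $X$ of dimension $n$ and rank $r\geq 2$. We study the $k$-dimensional Dehn functions of $\Gamma$ for $k\geq r$. If $X$ is a product of real or complex hyperbolic spaces, we compute their growth exponents in every dimension. For arbitrary $X$ we prove that they are linear up to a power of the logarithm as soon as $k\geq n-r$. For Hilbert modular groups we obtain the exact growth, which is $l\log l$ throughout the range $r\leq k\leq n-2$. It follows that Leuzinger's conjecture, according to which these functions are rational powers, fails for $SL_m(\mathcal O_{\mathbb K})$ whenever the number field $\mathbb K$ has infinitely many units.
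\end{abstract}

\section{Introduction and main results}

The $k$-dimensional Dehn function $\delta^k_\Gamma$ of a group $\Gamma$ records how much volume is needed to extend a $k$-sphere to a ball. For a uniform lattice acting on a symmetric space of dimension $n$ and rank $r$, these quasi-isometry invariants were computed by Leuzinger \cite{Le}: they are Euclidean for $k<r$ and linear for $k\geq r$. For an irreducible non-uniform lattice he predicted four regimes (\cite{Le}, Conjecture 1). The growth should be Euclidean for $k\leq r-2$, exponential for $k=r-1$, linear for $k=n-1$, and in between
\begin{equation}\label{conj}
\delta^k_\Gamma(l)\sim l^{q(k)}\quad\textup{with}\ \ 1\leq q(k)\in\mathbb Q\qquad (r\leq k\leq n-2).
\end{equation}
He settled the case $k=n-1$. He also proved the whole conjecture for real and complex hyperbolic lattices, using Young's work on Heisenberg groups \cite{Y1}, \cite{Y2}. Partial results for the other spaces of rank one are due to Gruber \cite{Gru}. The first two regimes go back to Thurston and Gromov and were established by Leuzinger and Young \cite{LY2}, after earlier work in $\mathbb Q$-rank one (\cite{Y3}, \cite{LY1}). These higher rank results stop at $k=r-1$.

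This paper is concerned with the range (\ref{conj}). Theorem 1 gives a formula for all the exponents $q(k)$ when the symmetric space is a product of real or complex hyperbolic spaces. Theorem 2 treats the top $r$ dimensions for all lattices. Both show that (\ref{conj}) needs logarithmic corrections. For Hilbert modular groups we obtain the complete list of Dehn functions (Corollary 1). What remains open is described in Section 5.

\subsection{The exponents for products of hyperbolic spaces}

Throughout, $G$ is a connected semisimple Lie group with trivial center and no compact factors. Its symmetric space $X$ has dimension $n$ and rank $r\geq 2$, and $\Gamma\subset G$ is an irreducible non-uniform lattice. By Margulis \cite{Ma}, $\Gamma$ is arithmetic. We write $f\prec g$ if $f(l)\leq Cg(Cl+C)+Cl+C$ for some $C$, and $f\sim g$ if $f\prec g\prec f$.

To a hyperbolic space $Y$ of real dimension $d+1$ we attach numbers $0=\theta(0)<\theta(1)<\dots<\theta(d)=1$. If $Y$ is real hyperbolic, we put $\theta(j)=j/d$. If $Y$ is complex hyperbolic and $d=2d'+1\geq 3$, we put
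$$
\theta(j)=\frac{j}{d+1}\quad(j\leq d'),\qquad\qquad \theta(j)=\frac{j+1}{d+1}\quad(j>d').
$$
For a product $X=Y_1\times\dots\times Y_r$ of such spaces we collect the numbers $\theta_i(j)$ of all factors, with multiplicities, in one list
$$
0=\lambda_1=\dots=\lambda_r<\lambda_{r+1}\leq\dots\leq\lambda_n=1 .
$$
Since $\theta(d-j)=1-\theta(j)$, the list has the symmetry $\lambda_{n+1-j}=1-\lambda_j$.

\begin{theorem} \textup{(Exponents)}\ \ Suppose that $X$ is a product of $r\geq 2$ real or complex hyperbolic spaces. Let $r\leq k\leq n-2$ and
$$
q=q(k)=\frac{\lambda_{k+2}}{\lambda_{k+1}} .
$$

\noindent\textup{(i)}\ \ If $q=1$, then\ \ $l\log l\prec\delta^k_\Gamma(l)\prec l(\log l)^{3r}$.

\noindent\textup{(ii)}\ \ If $q>1$, then\ \ $l^q(\log l)^{-q(r-1)}\prec\delta^k_\Gamma(l)\prec l^q(\log l)^{(2q+1)r}$.
\end{theorem}

For these lattices (\ref{conj}) is therefore true up to logarithms. For $r=1$ the formula for $q(k)$ returns the exponents found in \cite{Le}. In higher rank it produces a different pattern: the exponent equals $1$ except in isolated dimensions. For instance, for a lattice in $SO(5,1)\times SO(5,1)$ the exponents for $k=2,\dots,8$ are
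$$
1,\quad 2,\quad 1,\quad \tfrac32,\quad 1,\quad \tfrac43,\quad 1 .
$$

\subsection{Small codimension for arbitrary lattices}

Now let $X$ be arbitrary, and let $s\geq 1$ be the $\mathbb Q$-rank of $\Gamma$. We say that $\Gamma$ has \emph{solvable cusps} if the minimal parabolic $\mathbb Q$-subgroups are also minimal over $\mathbb R$. This holds for all Chevalley groups over rings of integers and for all lattices in products of groups of rank one.

\begin{theorem} \textup{(Small codimension)}\ \ Let $\Gamma$ be any irreducible non-uniform lattice in $G$, and let $n-r\leq k\leq n-1$.

\noindent\textup{(i)}\ \ We have\ \ $\delta^k_\Gamma(l)\prec l(\log l)^{3r}$.

\noindent\textup{(ii)}\ \ If $\Gamma$ has solvable cusps and $k\leq n-s-1$, then\ \ $\delta^k_\Gamma(l)\succ l\log l$.

\noindent\textup{(iii)}\ \ If $\Gamma$ has solvable cusps, $s=1$ and $k\leq n-2$, then\ \ $\delta^k_\Gamma(l)\sim l\log l$.
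\end{theorem}

By (i) and (ii), the prediction (\ref{conj}) fails for every lattice with solvable cusps and $s<r$. The range of $k$ in (i) cannot be enlarged: if the cusps are solvable, then $\delta^{n-r-1}_\Gamma(l)\succ l^{1+\varepsilon}$ for some $\varepsilon>0$ (see Section 3.2).

\begin{corollary} \textup{(Hilbert modular groups)}\ \ Let $\mathbb K$ be a totally real field of degree $r\geq2$ and $\Gamma=PSL_2(\mathcal O_{\mathbb K})$. Then
$$
\delta^k_\Gamma(l)\sim\begin{cases}
l^{\frac{k+1}{k}} & \textup{if}\ \ 1\leq k\leq r-2,\\
\exp(l^{1/k}) & \textup{if}\ \ k=r-1,\\
l\log l & \textup{if}\ \ r\leq k\leq 2r-2,\\
l & \textup{if}\ \ k=2r-1.
\end{cases}
$$
\end{corollary}

The new part of Corollary 1 is the third line. We point out that the extreme case $k=n-2$ of Theorem 2(iii) concerns hypersurfaces in a horosphere. It can also be deduced from the isoperimetric profile of polycyclic groups (\cite{CS}, \cite{Pi}).

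All our upper bounds use Poincar\'e duality. A cycle of codimension $p$ is a $p$-cocycle, and a primitive is obtained by evaluating this cocycle on cones over the $(p-1)$-cells. Averaging then turns estimates for the cones into estimates for the filling. The idea of averaging over translates of an efficient dual skeleton is taken from Young \cite{Y2}; in codimension one it is the argument of Coulhon and Saloff-Coste \cite{CS}. Other sources are credited where they are used.

\section{The proof of Theorem 1}

\subsection{Chains and cusps}

We pass to a neat, hence torsion-free, subgroup of finite index. Then $\Gamma$ acts freely and cocompactly on a contractible thick part $X_0\subset X$. Let $\FV^{k+1}_W(l)$ be the supremum of the filling volumes of integral $k$-cycles of volume at most $l$ in a space $W$. One has $\delta^k_\Gamma\sim\FV^{k+1}_{X_0}$ for $k\geq3$ and $\delta^2_\Gamma\prec\FV^3_{X_0}$ (\cite{Le}, Proposition 3). It thus suffices to estimate $\FV^{k+1}_{X_0}$, provided that the lower bounds for $k=2$ come from spheres.

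The symbol $\lesssim$ denotes an inequality up to a constant factor, and \emph{near} means within a constant distance. All such constants, also written $C$, depend only on $X$, $\Gamma$ and the cell structures.

Chains are compactly supported integral currents, and $\vol$ is their mass. The manifolds on which we need cells cover closed manifolds. We use lifts of smooth triangulations, their dual decompositions, and products of these. All of them have bounded geometry. The $\ell^1$-norm of a cellular chain or cochain $a$ is written $|a|$. In an oriented manifold, Poincar\'e duality identifies finite chains of dual cells of codimension $p$ with finitely supported $p$-cochains. It preserves norms and takes $\partial$ to $\pm\delta$.

The deformation theorem (\cite{Fe}, 4.2.9; \cite{E+}, 10.3.3) writes a chain $a$ with cellular boundary as $a=\bar a+\partial a'$. Here $\bar a$ is cellular, $|\bar a|+\vol a'\lesssim\vol a$, and both chains lie near the support of $a$. If $a$ is cellular we take $a'=0$. In particular, currents, Lipschitz chains and cellular chains give equivalent filling functions.

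\begin{lemma}\label{approx} Let $K$ be a finite-dimensional regular cell complex whose cells have boundedly many faces. Let $f$ be a chain map from its cellular chains to the chains of one of the manifolds above. Then there are a cellular chain map $\bar f$ and a chain homotopy $E$ between $f$ and $\bar f$ such that, for each cell $\sigma$,
$$
|\bar f\sigma|+\vol E\sigma\lesssim\sum_{\tau\subset\sigma}\vol f\tau ,
$$
and $\bar f\sigma$, $E\sigma$ lie near $\bigcup_{\tau\subset\sigma}\supp f\tau$. On a subcomplex where $f$ is cellular, $\bar f=f$.
\end{lemma}

\emph{Proof}.\ We use induction on $\dim\sigma$. The chain $a=f\sigma-E\partial\sigma$ has the cellular boundary $\bar f\partial\sigma$. Put $\bar f\sigma=\bar a$ and $E\sigma=a'$. \hfill$\Box$

\vspace{1ex}

If $s=1$, then $X_0$ is the complement of a family of uniformly separated open horoballs. The stabilizer in $\Gamma$ of each boundary horosphere acts cocompactly on it. These horospheres are mutually isometric, and $Z$ denotes one of them. The following reduction is the argument of \cite{G1}, 5.D, and of \cite{Le}, Theorem 5.

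\begin{lemma}\label{cusp} Let $s=1$ and $k\geq r$. Then $\FV^{k+1}_Z\prec\FV^{k+1}_{X_0}$. If $\FV^{k+1}_Z(l)\prec l^a(\log l)^b$ with $a\geq 1$ and $b\geq0$, then $\FV^{k+1}_{X_0}$ satisfies the same bound.
\end{lemma}

\emph{Proof}.\ The nearest point projection to a horoball restricts to a $1$-Lipschitz retraction $X_0\to Z$. This gives the first claim, for spheres as well as for cycles.

For the second claim let $f(l)=l+l^a(\log(l+2))^b$. This function is superadditive. By hypothesis, and by the deformation theorem for small $l$, a $k$-cycle in $Z$ of any volume $l>0$ has a filling of volume $\lesssim f(l)$. Now let $z$ be a $k$-cycle in $X_0$ of volume $l\geq1$. Since $k\geq r$, it bounds a chain of volume $\lesssim l$ in $X$ (\cite{Le}, Theorem 1). For some $t\in(0,1)$, the slices of this chain at depth $t$ in the horoballs are cycles of total volume $\lesssim l$. We replace the parts deeper than $t$ by fillings of the slices in their horospheres, and then retract the collars of width $t$ to $X_0$. The resulting filling has volume $\lesssim f(l)$. \hfill$\Box$

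\vspace{1ex}

For the rest of Section 2 let $X=Y_1\times\dots\times Y_r$ be as in Theorem 1. The lattice comes from an isotropic, absolutely simple group over a number field, and the factors correspond to the archimedean places. All local ranks are one, so $s=1$. If there is a complex place, the group has absolute rank one and each factor is $H^2\mathbb R$ or $H^3\mathbb R$. Otherwise all factors have the same root multiplicities and agree up to scale.

We use horospherical coordinates $Y_i=N_i\times\mathbb R$ at the cusp of $Z$. The height $h_i\in\mathbb R$ increases towards the cusp. It is normalized so that the volume element is $e^{-h_i}d\mu_i\,dh_i$, where $\mu_i$ is a Haar measure on $N_i$. Put $N=\prod N_i$, $\mu=\prod\mu_i$ and $h=\sum h_i$. The stabilizer of $Z$ in $\Gamma$ normalizes the lattice $\Gamma\cap N$, so it preserves $\mu$ and $h$. As it is cocompact on $Z$, we may assume that
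$$Z=\{h=0\}.$$
The height of a cell is the height of a chosen point in it. For a chain or cochain $a$ and $t\in\mathbb Z$, let $|a|_t$ be the norm of its part on the cells of height in $[t,t+1)$.

\subsection{Upper bounds}

We bound $\FV^{k+1}_Z$ in four steps. The first two produce cones which run out of the horoball. These cones are then used twice, in dimension $n-k-1$ and in dimension $k+1$.

\step{1}{Cones in one factor}
We omit the index $i$. Let $\phi_t(x,h)=(x,h-t)$ be the downward flow on $Y=N\times\mathbb R$. It stretches the first layer of $N$ by $e^{\theta(1)t}$ and, in the complex case, the center by $e^{2\theta(1)t}$. For $t\leq0$ it is $1$-Lipschitz. The \emph{shadow} of a cell is the union of the images under $\phi_t$, $t\geq0$, of a ball of radius $C$ around it.

There is a Lipschitz map $\psi:Y\to Y$ at bounded distance from the identity such that
\begin{equation}\label{psi}
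\vol\,(\phi_t\psi)_*\sigma\lesssim e^{\theta(j)t}\qquad\textup{for all $j$-simplices $\sigma$, $j\leq d$, and $t\geq 0$.}
\end{equation}
Indeed, in the real case, and for $j>d'$ in the complex case, (\ref{psi}) holds for every Lipschitz map. For $j\leq d'$ it holds if the $N$-component of $\psi|_\sigma$ is tangent to the first layer. By \cite{WY}, a Lipschitz map from a subset of $\mathbb R^{d'}$ to the Heisenberg group $N$ with its Carnot metric extends to $\mathbb R^{d'}$, with a bounded loss in the Lipschitz constant. We use this to define the $N$-component inductively on the $d'$-skeleton, starting with the identity on the vertices and keeping the height. The constants are uniform because each simplex can first be moved near a base point by a translation and a dilation. Over the remaining simplices we extend by geodesic coning.

Follow the geodesic homotopy from the identity to $\psi$, and then the flow $\phi_t$. This is a map $[0,\infty)\times Y^{(d)}\to Y$. We divide $[0,\infty)$ into unit intervals, apply Lemma \ref{approx} and sum over the intervals. With the appropriate sign, we obtain an operator $D$ from simplices of dimension $j\leq d$ to locally finite $(j+1)$-chains such that $\partial D+D\partial=\id$. The chain $D\sigma$ lies near the shadow of $\sigma$, and
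\begin{equation}\label{one}
|D\sigma|_t\lesssim e^{\theta(j)(h(\sigma)-t)} .
\end{equation}

\step{2}{Cones in the product}
We give $X$ the product cell structure. The shadow of a cell is the product of the shadows of its factors.

\begin{lemma}\label{cones} Let $m\leq n-1$. There is an operator $D$ of degree one, from cells of $X$ of dimension at most $m$ to locally finite chains, with $\partial D+D\partial=\id$. The chain $D\sigma$ lies near the shadow of $\sigma$, and
$$
|D\sigma|_t\lesssim(1+|h(\sigma)-t|)^{r-1}\,e^{\lambda_{m+1}(h(\sigma)-t)} .
$$
\end{lemma}

\emph{Proof}.\ Let $b_i$ be the number of $j$ with $\theta_i(j)\leq\lambda_{m+1}$. Then $\sum b_i\geq m+1$. Let $D_i$ be the operator of STEP 1 on the simplices of $Y_i$ of dimension less than $b_i$, and zero on the others. The chain map
$$\pi_i=\id-\partial D_i-D_i\partial$$
vanishes in dimensions less than $b_i$. It equals $\id-D_i\partial$ in dimension $b_i$, and $\id$ in higher dimensions. So both $D_i$ and $\pi_i$ satisfy (\ref{one}) with $\lambda_{m+1}$ in place of $\theta(j)$. With the usual signs for graded tensor products, put
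$$
D=\sum_{i=1}^r\pi_1\otimes\dots\otimes\pi_{i-1}\otimes D_i\otimes\id\otimes\dots\otimes\id .
$$
The sum telescopes to $\partial D+D\partial=\id-\pi_1\otimes\dots\otimes\pi_r$. The last term vanishes in dimensions less than $\sum b_i$, and hence in dimensions at most $m$. Finally, a total loss of height $t'$ can be distributed among the factors in $\lesssim(1+|t'|)^{r-1}$ ways, each of which contributes $\lesssim e^{\lambda_{m+1}t'}$. \hfill$\Box$

\step{3}{A filling which decays in the horoball}
Let $z$ be a $k$-cycle in $Z$ of volume at most $l$, where $l$ is large. Translation by $g\in N$ is an isometry of $Z$, so it is enough to fill some $gz$. We deform $z$ to a cellular cycle $\sum z_\kappa\kappa$ near $Z$ with $\sum|z_\kappa|\lesssim l$. Then we apply Lemma \ref{approx} to the map $\kappa\mapsto g\kappa$ and the dual cell structure. This gives a finitely supported cocycle $u_g$ of degree $p=n-k$ with
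$$
|u_g(\sigma)|\lesssim\sum_{\kappa:\ g\kappa\ \textup{near}\ \sigma}|z_\kappa| .
$$
Take $D$ from Lemma \ref{cones} with $m=p-1$. Its exponent is $\lambda_p=1-\lambda_{k+1}$. Define a $(p-1)$-cochain by $v_g(\tau)=u_g(D\tau)$. Since $X$ is contractible, $u_g$ has a finitely supported primitive. Hence it vanishes on the locally finite cycles $\sigma-D\partial\sigma$, which says that $\delta v_g=u_g$.

We estimate $v_g$ up to a height $T'$, to be chosen below. Suppose that $D\tau$ comes near $g\kappa$. Then $\tau$ is near a point vertically above $g\kappa$, and $h_i(\tau)\geq h_i(\kappa)-C$ for all $i$. So all relevant cells of height at most $T'+1$ lie in $gK$, for a compact set $K\subset X$ which does not depend on $g$. Let $K'\subset N$ be the projection of the $C$-neighborhood of $K$. As $N$ is amenable, there is a compact set $\Omega\subset N$ with $0<\mu(\Omega K')\leq2\mu(\Omega)$. Choose $g\in\Omega$ uniformly at random, and fix $\kappa$ and $t\leq T'$. We make four observations.
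\begin{itemize}
\item The vectors $(h_1(\tau),\dots,h_r(\tau))$ of the relevant cells of height in $[t,t+1)$ lie in $\lesssim(1+|t|)^{r-1}$ unit cubes.
\item Each of these cubes accounts for $\lesssim\mu(\Omega)e^{-t}$ cells $\tau$ in $\Omega K$, by the form of the volume element.
\item For each such $\tau$, the part of $D\tau$ near $Z$ has norm $\lesssim(1+|t|)^{r-1}e^{\lambda_pt}$.
\item A given cell is near $g\kappa$ with probability $\lesssim1/\mu(\Omega)$, and only if it is near $Z$.
\end{itemize}
Multiplying and summing over $\kappa$, we find that the mean of our upper bound for $|v_g|_t$ is $\lesssim l(1+|t|)^{2r-2}e^{-\lambda_{k+1}t}$. Since $\sum(1+|t|)^{-2}<\infty$, there is a single $g$ with
\begin{equation}\label{decay}
|v_g|_t\lesssim l\,(1+|t|)^{2r}e^{-\lambda_{k+1}t}\qquad\textup{for all}\ t\leq T'.
\end{equation}
The constant does not depend on $T'$, and $v_g$ vanishes below height $-C$.

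Define $T$ by $e^{\lambda_{k+1}T}=C_1l(\log l)^{2r}$, with $C_1$ so large that the bound (\ref{decay}) is less than $1$ for $t\geq T$, and take $T'=2T$. Being integral, $v_g$ vanishes between the heights $T+1$ and $2T$. We may therefore discard its part above $T+1$ without changing its coboundary. What remains is dual to a finite chain. By Lemma \ref{approx} we turn it into a chain $\beta$ of the original cell structure. This chain lies in $\{-C\leq h\leq T+C\}$ and satisfies (\ref{decay}). Its boundary lies near $Z$, and $\partial\beta-gz$ bounds a chain of volume $\lesssim l$ near $Z$.

\step{4}{Return to the horosphere}
Now take $D$ from Lemma \ref{cones} with $m=k+1$. Let $\gamma$ be the part of $D\beta$ on the cells of non-negative height. It is a finite chain, and $\beta'=\beta-\partial\gamma$ has the same boundary as $\beta$. Clearly $\beta'$ vanishes below height $-C$. It also vanishes above height $C$, because $\beta=\partial D\beta+D\partial\beta$ and $D\partial\beta$ vanishes there. So $\beta'$ lies near $Z$. By Lemma \ref{cones} and (\ref{decay}),
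$$
|\beta'|\lesssim\sum_{-C\leq t\leq T+C}|\beta|_t\,(1+|t|)^{r-1}e^{\lambda_{k+2}t}
\lesssim l\,T^{3r}e^{(\lambda_{k+2}-\lambda_{k+1})T}\lesssim l^q(\log l)^{(2q+1)r}.
$$
A bounded neighborhood of $Z$ admits a Lipschitz retraction to $Z$, so $gz$ has a filling of this size in $Z$. Together with Lemma \ref{cusp}, this proves both upper bounds in Theorem 1.

\subsection{Lower bounds}

As in \cite{E+}, we bound filling volumes from below by integrating closed forms.

\begin{lemma}\label{cube} Let $Y=N\times\mathbb R$ be one factor and $1\leq a\leq d$. There are a smooth singular $a$-cube $B$ in $N$ and a closed $a$-form $\omega$ on $N$ with $\int_B\omega\neq0$ such that, for $t\geq0$,
$$
\vol(B\times\{-t\})\lesssim e^{\theta(a)t},\qquad \vol(\partial B\times\{-t\})\lesssim e^{\theta(a-1)t},
$$
and such that the pull-back of $\omega$ to $Y$ has norm $\lesssim e^{\theta(a)h}$ everywhere.
\end{lemma}

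\emph{Proof}.\ In the real case take $\omega=dx_1\wedge\dots\wedge dx_a$ and the corresponding coordinate cube. On the Heisenberg group use coordinates $(x,y,z)\in\mathbb R^{d'}\times\mathbb R^{d'}\times\mathbb R$ in which $dx_i$, $dy_i$ and $\vartheta=dz-\sum y_idx_i$ are left-invariant. For $a\leq d'$ make the same choice as in the real case. For $a>d'$ take the closed invariant form
$$
\omega=\vartheta\wedge dx_1\wedge\dots\wedge dx_{d'}\wedge dy_1\wedge\dots\wedge dy_{a-d'-1}.
$$
If $a\geq d'+2$, the corresponding coordinate cube works. If $a=d'+1$, put $B(x,t)=(x,t\nabla f(x),tf(x))$ on $[0,1]^{d'}\times[0,1]$, where $f\geq0$ is a non-zero bump function in the open cube. Then $\vartheta$ vanishes on all faces of $B$, and $\int_B\omega=\pm\int f$. \hfill$\Box$

\vspace{1ex}

Put $c=\lambda_{k+2}$. Let $a_i$ be the number of $j$ with $\theta_i(j)<c$, and let
$$b=k+1-\sum a_i\geq0 .$$
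Then $b=0$ exactly if $q>1$. At least $k+2$ entries of our list are at most $c$. Hence there is a set $S$ of $b+1$ indices $i$ with $\theta_i(a_i)=c$.

Choose $B_i$ and $\omega_i$ by Lemma \ref{cube} with $a=a_i$. We want $\omega_i$ to have norm $\lesssim e^{ch_i}$ on $Y_i$. By the description of the factors in Section 2.1, $\theta_i(a_i)\neq c$ occurs only for $Y_i=H^2\mathbb R$ and $c=\frac12$. In that case we replace $\omega_i$ by $d(\chi(h_i)f(x))$. Here $f$ has compact support and different values at the ends of $B_i$, while $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. This form has the required bound.

Let $V_i=B_i\times(-\infty,0]$ and $W_i=\partial V_i$. Up to signs, $W_i$ is the sum of a lid $B_i\times\{0\}$ and a wall $\partial B_i\times(-\infty,0]$. For $T\geq1$ and a set $S'$ of indices, let $\beta(S')$ be the slice of
$$\prod_{i\in S'}V_i\times\prod_{i\notin S'}W_i$$
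by the horosphere $Z_T=\{h=-T\}$, which is isometric to $Z$. This is a finite sum of products of the $B_i$ or $\partial B_i$ with faces of the simplex $\{h_i\leq0,\ \sum h_i=-T\}$. The chain $\beta(S)$ has dimension $k+1$, and
$$z:=\partial\beta(S)=\sum_{i\in S}\pm\,\beta(S\setminus\{i\}).$$
In each term of $z$, the volume density grows like $e^{c|h_i|}$ in the $b$ factors $V_i$, and at most like $e^{\theta_i(a_i-1)|h_i|}$ in the walls. We have $\theta_i(a_i-1)<c$, and therefore $\theta_i(a_i-1)\leq\lambda_{k+1}$. Integration over the faces of the simplex gives
\begin{equation}\label{bdry}
\vol z\lesssim T^{b-1}e^{cT}\ \ \textup{if}\ b\geq1,\qquad\quad \vol z\lesssim T^{r-1}e^{\lambda_{k+1}T}\ \ \textup{if}\ b=0 .
\end{equation}

Let $\omega$ be the wedge product of $\omega_1,\dots,\omega_r$ and of the forms $dh_i$ for all but one $i\in S$. It is closed and has norm $\lesssim e^{-cT}$ on $Z_T$. It vanishes on each piece of $\beta(S)$ which involves a wall. Hence
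$$\int_{\beta(S)}\omega=\pm\frac{T^b}{b!}\prod_i\int_{B_i}\omega_i .$$
By Stokes' theorem, every filling of $z$ in $Z_T$ has volume $\gtrsim T^be^{cT}$. Comparison with (\ref{bdry}) and Lemma \ref{cusp} yields the lower bounds in Theorem 1.

If $k=2$, then $r=2$, and $\beta(S)$ is parametrized by a product of three intervals or by the product of an interval and a disc. So $z$ is a sphere, as required. This completes the proof of Theorem 1.

\section{The proof of Theorem 2}

We use reduction theory in the following form. For a parabolic $\mathbb Q$-subgroup $P$ let $X=N_P\times X_P\times\mathfrak a_P$ be the rational horospherical decomposition, where $\dim\mathfrak a_P\leq s$. Let $\mathfrak a_P^+$ be the closed positive cone and $2\rho_P$ the sum of the roots in $N_P$, counted with multiplicities.

\begin{proposition}\label{tiling} \textup{(Saper, \cite{Sa})}\ The thick part $X_0$ can be chosen as a $\Gamma$-invariant, cocompact submanifold with corners whose closed faces $F_P$ are indexed by the proper parabolic $\mathbb Q$-subgroups. Each $F_P$ lies in a slice of $X$ with constant $\mathfrak a_P$-coordinate. Together with $X_0$, the sets $F_P\times\mathfrak a_P^+$ form a $\Gamma$-invariant tiling of $X$. The projections $(y,H)\mapsto y$ combine to a continuous, piecewise smooth retraction $\pi:X\to X_0$.
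\end{proposition}

Put $J=1$ on $X_0$ and $J(y,H)=e^{2\rho_P(H)}$ on $F_P\times\mathfrak a_P^+$. Then $\log J$ is $\Gamma$-invariant, Lipschitz, and comparable to $\|H\|$. The differential of $\pi$ stretches the root space of $\alpha$ by $e^{\alpha(H)}\geq1$, is isometric along $X_P$, and annihilates $\mathfrak a_P$. So $\pi$ multiplies volumes of any dimension by at most $J$. The volume element of the tile is $J^{-1}dy\,dH$. There are finitely many faces modulo $\Gamma$, each with compact quotient. Therefore
\begin{equation}\label{J}
\int_{\Gamma\backslash\{x\,:\,d(x,X_0)\leq L\}}J\lesssim L^s\qquad(L\geq1).
\end{equation}

\subsection{Theorem 2(i): Almost linear fillings}

Let $p=n-k$, so that $1\leq p\leq r$, and let $z$ be a $k$-cycle in $X_0$ of volume at most $l\geq2$. We triangulate $X$ with bounded geometry; the triangulation is not $\Gamma$-invariant. We deform $z$ to a cycle of dual cells, that is, to a $p$-cocycle $u$ supported near $X_0$ with $|u|\lesssim l$. Since $k\geq n-r\geq r$, Theorem 1 of \cite{Le} gives $u=\delta w$ with $|w|\lesssim l$. We shall find a finitely supported primitive $v$ of $u$ with
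\begin{equation}\label{goal}
\sum_\sigma J(x_\sigma)|v(\sigma)|\lesssim l(\log l)^{3r},
\end{equation}
where $x_\sigma$ is a point of $\sigma$. Applying $\pi$ to the dual chain of $v$ and to the trace of the deformation then proves (i).

The cochain $v$ comes from cones towards random chambers at infinity, one chamber for each simplex. This device was used by Leuzinger and Young below the rank \cite{LY2}.

\step{1}{Cones in the Tits building}
Let $\Delta$ be the Tits building of $X$, regarded as a simplicial complex of dimension $r-1$. For each chamber $\eta$ there are operators $c_\eta$ on the augmented chain complex of $\Delta$, defined in degrees $-1,\dots,r-2$, with $\partial c_\eta+c_\eta\partial=\id$. They have bounded norm and depend $G$-equivariantly on $\eta$ (compare \cite{G2}, \cite{LMM}).

We recall the construction. In a model apartment, the convex hull of the base chamber and a simplex $\xi$ is contractible or is the whole $(r-1)$-sphere. So we can inductively choose $c(\xi)$ in this hull as a filling of $\xi-c(\partial\xi)$. For a general pair $(\eta,\xi)$ we transport this chain to an apartment containing $\eta$ and $\xi$. The result does not depend on the apartment, because any two such apartments contain the hull. There are finitely many $G$-orbits of pairs, so the dependence on $(\eta,\xi)$ is measurable.

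Let $\nu_x$ be the probability measure on the chambers which is invariant under the stabilizer $K_x$ of $x\in X$. For the simplices $\sigma$ of $X$ of dimension at most $p-1$, choose independent chambers $\eta_\sigma$ with laws $\nu_{x_\sigma}$. The formulas
$$\varphi(\emptyset)=\emptyset,\qquad\varphi(\sigma)=c_{\eta_\sigma}\varphi(\partial\sigma)$$
define an augmentation preserving chain map from the $(p-1)$-skeleton of $X$ to $\Delta$, with $|\varphi(\sigma)|\lesssim1$. This is where we use $p\leq r$. Let $\Xi_\sigma$ be the set of simplices of $\Delta$ which occur in some $\varphi(\tau)$ with $\emptyset\neq\tau\subset\sigma$.

If all $\eta_\tau$, $\tau\subset\sigma$, had the law $\nu_{x_\sigma}$, then the law of $\Xi_\sigma$ would be $K_{x_\sigma}$-invariant. The actual joint law has bounded density with respect to this one, since $d\nu_x/d\nu_{x'}$ is bounded for $x$ near $x'$. Moreover, $K_{x_\sigma}$ is transitive on the simplices of each type. Consequently, for every measurable set $\mathcal A$ of simplices of $\Delta$,
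\begin{equation}\label{law}
\textup{Prob}(\Xi_\sigma\cap\mathcal A\neq\emptyset)\lesssim\nu_{x_\sigma}\{\eta:\ \textup{some face of $\eta$ lies in}\ \mathcal A\}.
\end{equation}

\step{2}{A chain homotopy}
Let $L\geq1$. For $x\in X$ and a point $\zeta\in\Delta$, let $t\mapsto R(t,x,\zeta)$ be the unit speed ray from $x$ to $\zeta$. For a simplex $\xi$ of $\Delta$ we call $R([0,L],x,\xi)$ the \emph{sector} from $x$ to $\xi$, and $R(L,x,\xi)$ its \emph{end}. The map $R$ is $1$-Lipschitz in $t$ and in $x$, and it is $L$-Lipschitz in $\zeta\in\xi$ because sectors are flat.

Order the vertices of $X$, and let $A$ be the Alexander--Whitney diagonal. Then $(\id\otimes\varphi)A\sigma$ is a chain in $X\times\Delta$ whose projection to $X$ is $\sigma$. Hence
$$\sigma\longmapsto R_*\big([0,L]\times(\id\otimes\varphi)A\sigma\big)$$
is a chain homotopy starting at the identity. Applying Lemma \ref{approx} to $[0,1]\times X^{(p-1)}$ makes it cellular. We obtain operators $\Pi$ and $\Psi$ with
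$$\partial\Pi+\Pi\partial=\Psi-\id,\qquad|\Pi\sigma|\lesssim L^r .$$
The chain $\Pi\sigma$ lies near the sectors from $x_\sigma$ to the simplices in $\Xi_\sigma$, and $\Psi\sigma$ lies near their ends.

For a $(p-1)$-simplex $\sigma$ let $a_\sigma$ be the number of simplices of $\supp w$ near these ends. Let $b_\sigma$ be the sum of $|u(\kappa)|$ over the simplices $\kappa$ near these sectors.

\step{3}{Two expectations}
Let $x_0\in X$ be a base point, $\mathfrak a^+$ a closed real Weyl chamber and $2\rho$ the sum of the positive roots. There is an $\varepsilon>0$ with $2\rho(H)\geq\varepsilon\|H\|$ on $\mathfrak a^+$. By the integration formula in polar coordinates, the unit neighborhood of the orbit $K_{x_0}\exp(H)x_0$ has volume $\gtrsim e^{2\rho(H)}$. So there are $\gtrsim e^{\varepsilon\|H\|}$ disjoint balls of any fixed radius with centers on this orbit. By homogeneity, the proportion of the orbit near a given point is $\lesssim e^{-\varepsilon\|H\|}$. A sector is covered by $\lesssim L^r$ unit balls. Thus (\ref{law}) gives
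\begin{equation}\label{Ea}
\mathbb E\,a_\sigma\lesssim l\,L^re^{-\varepsilon L}.
\end{equation}

Next fix a point $y$ near $X_0$. Let $P(x)$ be the $\nu_x$-probability that the sector from $x$ to a chamber comes near $y$. Moving $x$ by a bounded amount moves each sector by a bounded amount, and changes $\nu_x$ and $J(x)$ by bounded factors. Let $y_1,\dots,y_M$, with $M\lesssim L^r$, be the centers of unit balls which cover one sector from $x_0$ to a chamber. Then
$$
\sum_\sigma J(x_\sigma)P(x_\sigma)\lesssim\sum_{j=1}^M\int_GJ(gx_0)\,\mathbf 1\{d(gy_j,y)\leq C\}\,dg .
$$
The integrands vanish unless $d(gx_0,X_0)\leq L+C$. Since $y$ is near $X_0$, the ball $B(y,C)$ contains only boundedly many points of any $\Gamma$-orbit. We fold each integral to $\Gamma\backslash G$ and apply (\ref{J}), which bounds it by a constant times $L^s$. Summing over the support of $u$ and using (\ref{law}), we get
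\begin{equation}\label{Eb}
\sum_\sigma J(x_\sigma)\,\mathbb E\,b_\sigma\lesssim l\,L^{r+s}.
\end{equation}

\step{4}{Choice of the chambers}
Each $\eta_\tau$ influences at most $M'\lesssim1$ of the variables $a_\sigma,b_\sigma$, and each variable depends on at most $2^p$ chambers. We fix the chambers one after another. By Markov's inequality, each can be chosen so that none of the conditional expectations grows by a factor greater than $2M'$. In the end $a_\sigma\lesssim\mathbb E\,a_\sigma$ and $b_\sigma\lesssim\mathbb E\,b_\sigma$ hold for all $\sigma$ at once.

Take $L=C_2\log l$ with $C_2$ large. Then (\ref{Ea}) forces $a_\sigma=0$ for all $\sigma$, so $w\circ\Psi=0$. The finitely supported cochain $v=-u\circ\Pi$ therefore equals $w+\delta(w\circ\Pi)$, and $\delta v=u$. Finally $|v(\sigma)|\lesssim L^rb_\sigma$, so (\ref{Eb}) and $s\leq r$ give (\ref{goal}). This proves Theorem 2(i).

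\subsection{Theorem 2(ii): A logarithmic loss}

Let $P$ be a minimal parabolic $\mathbb Q$-subgroup and $N=N_P$. As $P$ is minimal over $\mathbb R$, we have $X=N\times\mathfrak a$ with $\dim N=n-r$. We may assume that $F_P=N\times\mathfrak a'$, where $\mathfrak a'\subset\mathfrak a$ is the common kernel of the rational characters. It has dimension $r-s$, and $\rho$ vanishes on it.

The pull-back $\omega_N$ of the volume form of $N$ is closed, and its norm at $x=(g,H)$ is proportional to $e^{2\rho(H)}$. The volume of $(\Gamma\cap N)\backslash Nx$ is proportional to $e^{-2\rho(H)}$. This volume is bounded below for $x\in X_0$, because the injectivity radius of $\Gamma\backslash X$ is bounded below there. So $\omega_N$ is bounded on $X_0$.

Put $b=k+1-(n-r)$, so that $1\leq b\leq r-s$. Fix a cube $B\subset N$ and a vector $H_0$ in the interior of $\mathfrak a^+$ with $2\rho(H_0)=1$. Let $B_T=\exp(TH_0)B\exp(-TH_0)$, and let $C_T\subset\mathfrak a'$ be a $b$-dimensional cube of side $\varepsilon T$ centered at $0$. For small $\varepsilon>0$ we have $\alpha(TH_0-H)\geq\varepsilon T$ for all positive roots $\alpha$ and all $H\in C_T$. It follows that
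$$\vol(B_T\times\{H\})\lesssim e^T,\qquad\vol(\partial B_T\times\{H\})\lesssim e^{(1-\varepsilon)T}.$$
Hence the sphere $\partial(B_T\times C_T)\subset X_0$ has volume $\lesssim T^{b-1}e^T$. The wedge product of $\omega_N$ with a constant $b$-form on $\mathfrak a$ which restricts to the volume form of $C_T$ is closed and bounded on $X_0$. Its integral over $B_T\times C_T$ has absolute value $\gtrsim T^be^T$. So every filling in $X_0$ has volume $\gtrsim T^be^T$, which proves (ii).

For $b=0$ the same argument gives spheres of volume $\lesssim e^{(1-\varepsilon)T}$ with filling volume $\gtrsim e^T$. This is the assertion about $k=n-r-1$ made after Theorem 2.

\subsection{Theorem 2(iii): A single logarithm}

By (ii) and Lemma \ref{cusp} it remains to show that $\FV^{k+1}_Z(l)\prec l\log l$. The horosphere $Z$ is a solvable Lie group with a left-invariant metric. Its stabilizer $\Lambda\subset\Gamma$ is amenable and acts freely and cocompactly. We need two known facts.

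\begin{proposition}\label{horo} \textup{(a) (Leuzinger--Young, \cite{LY1})}\ A horosphere whose center lies in no proper join factor of $\Delta$ is Lipschitz $(r-2)$-connected. That is, for $j\leq r-2$ every Lipschitz map of $S^j$ into it extends to the ball, with a bounded loss in the Lipschitz constant.

\textup{(b) (Higes--Peng, \cite{HP})}\ A connected Lie group with a left-invariant Riemannian metric has finite Assouad--Nagata dimension. Thus for every $R>0$ it has a cover by sets of diameter $\lesssim R$ such that each ball of radius $4R$ meets a number of members bounded independently of $R$.
\end{proposition}

Part (a) applies to $Z$, whose center is the regular direction dual to $\rho$. In particular $Z$ is undistorted in $X$. Balls in $X$ contain exponentially many points of an orbit of $\Gamma\cap N$, so $Z$ has exponential growth.

We triangulate $Z$ invariantly under $\Lambda$, with simplices of diameter at most $1$. A $k$-cycle of volume at most $l\geq2$ gives a finitely supported cocycle $u$ with $|u|\lesssim l$. Its degree is now $p=n-1-k$, and $1\leq p\leq r-1$. The use of covers at all scales below follows \cite{Y3}; for random partitions derived from such covers compare \cite{NS}.

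\step{1}{Large simplices}
Consider the abstract simplex on the set of all vertices of $Z$. By Proposition \ref{horo}(a), its $p$-skeleton can be mapped to $Z$ so that on each face the Lipschitz constant is at most a constant times the diameter of the vertex set. On the simplices of $Z$ we take the identity. Lemma \ref{approx} gives a cellular chain map $\Sigma$ with $\Sigma\sigma=\sigma$ for the simplices of $Z$. If $y_0,\dots,y_j$, $j\leq p$, have diameter at most $R\geq 1$, then $\Sigma[y_0,\dots,y_j]$ has norm $\lesssim R^j$ and lies within distance $\lesssim R$ of $y_0$. It is zero if two of the vertices coincide.

\step{2}{A random homotopy}
For $R=2^i$, $i\geq1$, cover the vertex set as in Proposition \ref{horo}(b), and pick a vertex $y_U$ in each member $U$. Choose numbers $t_U\in[0,1]$ uniformly and independently, for all members at all scales. Put $f_i(x)=y_U$, where $U$ minimizes $d(x,U)+Rt_U$. Then $d(x,U)\leq R$ and $d(x,f_i(x))\lesssim R$. Put $f_0=\id$.

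Suppose that $f_i$ takes at least $j+1$ values on the vertices of a simplex, one of which is $x$. Then $j+1$ of the boundedly many numbers $d(x,U)+Rt_U$ with $d(x,U)\leq R+1$ lie within $2$ of each other. This has probability $\lesssim R^{-j}$.

Let $L=2^I$ and $\Psi=\Sigma\circ(f_I)_*$. Order the vertices of $Z$. For $m\leq p-1$ the prism operator
$$
\Pi[x_0,\dots,x_m]=\sum_{i=0}^{I-1}\sum_{j=0}^m(-1)^j\,\Sigma[f_ix_0,\dots,f_ix_j,f_{i+1}x_j,\dots,f_{i+1}x_m]
$$
satisfies $\partial\Pi+\Pi\partial=\Psi-\id$. By independence, a term of index $i$ is non-zero with probability $\lesssim2^{-ij}2^{-i(m-j)}=2^{-im}$. Its norm is $\lesssim2^{i(m+1)}$. Hence
\begin{equation}\label{EPi}
\mathbb E\,|\Pi\sigma|\lesssim\sum_{i<I}2^i\leq L ,
\end{equation}
and $\Pi\sigma$ lies within distance $\lesssim L$ of $\sigma$.

\step{3}{Averaging}
Choose a maximal $L$-separated net in $Z$. For each net point $x$, consider the chains $\Sigma[y_{U_0},\dots,y_{U_p}]$, where the $U_j$ belong to the cover at scale $L$ and meet $B(x,4L)$. Together they involve $\lesssim L^p$ simplices, all within distance $\lesssim L$ of $x$. Let $\mathcal P$ be the set of simplices obtained from all net points. It contains the support of $\Psi\sigma$ for every $p$-simplex $\sigma$.

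Since $\Lambda$ is amenable, there is a finite non-empty set $F\subset\Lambda$ such that the $CL$-neighborhood of $F\cdot\supp u$ contains $\lesssim\#F$ simplices. The implied constant is independent of $u$ and $L$. Choose $g\in F$ uniformly at random.

The balls of radius $L/3$ around the net points are disjoint and have volume $\gtrsim e^{\varepsilon L}$ for some $\varepsilon>0$. So $F\cdot\supp u$ contains $\lesssim\#F\cdot L^pe^{-\varepsilon L}$ simplices of $\mathcal P$. As $\Lambda$ acts freely, the probability that $\supp(gu)$ meets $\mathcal P$ is $\lesssim l\,L^pe^{-\varepsilon L}$. This is less than $\frac12$ for a suitable $L\lesssim\log l$.

Put $v=-(gu)\circ\Pi$. Only the $\lesssim\#F$ simplices $\sigma$ in the $CL$-neighborhood of $F\cdot\supp u$ can have $v(\sigma)\neq0$. Summing over these and using (\ref{EPi}), we find
$$
\mathbb E\,|v|\leq\frac{|u|}{\#F}\sum_\sigma\mathbb E\,|\Pi\sigma|\lesssim lL .
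$$
So there is an outcome with $|v|\lesssim l\log l$ and $(gu)\circ\Psi=0$. For each $p$-simplex $\sigma$, the cocycle $gu$ vanishes on the cycle $\Psi\sigma-\sigma-\Pi\partial\sigma$, because $Z$ is contractible. Hence $\delta v=gu$. The dual chain of $g^{-1}v$, together with the trace of the deformation, is the required filling. This completes the proof of Theorem 2.

\section{Basic examples}

\subsection{The exponents in Theorem 1}

By Section 2.1 there are three kinds of spaces $X$ in Theorem 1. We list the dimensions $r\leq k\leq n-2$ in which $q(k)>1$. In all others $q(k)=1$.

\begin{enumerate}
\item $X=(H^{d+1}\mathbb R)^r$. An example is $SO(d+1,1)$ over the integers of a totally real field of degree $r$. For $k+1=r(j+1)$ with $1\leq j\leq d-1$, we have $q(k)=\frac{j+1}{j}$.

\item $X=(H^{d'+1}\mathbb C)^r$. An example is $SU(d'+1,1)$ over the integers of a CM field of degree $2r$. For $k+1=r(j+1)$ with $1\leq j\leq 2d'$, the exponent $q(k)$ is $\frac{j+1}{j}$, $\frac{j+2}{j}$ or $\frac{j+2}{j+1}$ according as $j<d'$, $j=d'$ or $j>d'$.

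\item $X=(H^2\mathbb R)^{r_1}\times(H^3\mathbb R)^{r_2}$ with $r_2\geq1$. The example is $SL_2(\mathcal O_{\mathbb K})$ for a field with $r_1$ real and $r_2$ complex places. The only exceptional dimension is $k=[\mathbb K:\mathbb Q]-1$, where $q(k)=2$.
\end{enumerate}

Theorem 2 also covers higher $\mathbb Q$-rank. For $SL_m(\mathcal O_{\mathbb K})$ we have $s=m-1$ and $r=(m-1)(r_1+r_2)$. There are thus at least $(m-1)(r_1+r_2-1)$ dimensions in which the Dehn function lies between $l\log l$ and $l(\log l)^{3r}$.

\subsection{Hilbert modular groups}

\emph{Proof of Corollary 1}.\ Here $n=2r$ and $s=1$. The first line is known from \cite{Y3} and \cite{LY2}, the last is Theorem 3 of \cite{Le}, and the third is Theorem 2(iii).

Let $k=r-1$. For $r=2$ the claim is in \cite{LP}. For $r\geq3$ the lower bound is due to \cite{LY2}. It is also realized by the cycle of Section 2.3, which is now a sphere of volume $\lesssim T^{r-1}$ in a flat and has filling volume $\gtrsim e^T$.

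The upper bound is a standard argument. A mass minimizing filling in $X$ of a $k$-cycle of volume $l$ has volume $\lesssim l^{(k+1)/k}$. By the monotonicity formula it stays within distance $\lesssim l^{1/k}$ of its boundary. The retraction of Proposition \ref{tiling} therefore multiplies its volume by at most $\exp(Cl^{1/k})$. \hfill$\Box$

\section{Some remaining questions}

Our results leave three problems open.

First, the powers of the logarithm in Theorem 1 and Theorem 2(i) have not been optimized. We know the exact power only in the situation of Theorem 2(iii).

Second, we do not determine the exponents for $r\leq k<n-r$ if $X$ has quaternionic or octonionic factors, or irreducible factors of higher rank. The proof of Theorem 1 depends on cones whose growth rates in complementary dimensions satisfy $\theta(j)+\theta(d-j)=1$, and we have no such cones in these spaces. It is natural to ask whether (\ref{conj}) holds for all lattices up to a power of the logarithm.

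Finally, Conjecture 1 of \cite{Le} is stated for $S$-arithmetic groups. Our duality arguments require $X$ to be a manifold and do not cover building factors.

\end{document}
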